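\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\kk}{\kappa}
\newcommand{\Ld}{\Lambda}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\ind}{\mathbf{1}}
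\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\begin{document}

\title[Non-relativistic limit at statistical equilibrium]
{On the non-relativistic limit of the nonlinear Klein--Gordon equation
at statistical equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the undamped defocusing complex Klein--Gordon equation on the
two-dimensional torus, with a Wick-ordered nonlinearity of any odd degree and
with initial data drawn from its Gibbs measure. We prove that, as the speed of
light $c$ tends to infinity and after the rest energy is factored out, the
solution converges to the Gibbs dynamics of the nonlinear Schr\"odinger equation
constructed by Bourgain and by Deng, Nahmod, and Yue. The convergence is almost
sure, holds on every bounded time interval, and takes place along the continuous
parameter $c$. In $H^{-\dl}$, $0<\dl\le\frac18$, the error is exactly
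$c^{-\dl/2+o(1)}$. The proof builds on Zine's idea of treating the parameter of a
singular limit as an additional time variable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{$P(\Phi)_2$-measure and dynamics}
Fix an integer $r\ge1$, and equip $\T^2=(\R/2\pi\Z)^2$ with the normalized
Lebesgue measure. Given independent standard complex Gaussian variables
$\{g_n,h_n\}_{n\in\Z^2}$, let $\mu$ and $\mu_0$ be the laws of the free field and
the white noise
\[
\phi=\sum_{n\in\Z^2}\frac{g_n}{\jb n}e^{in\cdot x},\qquad
\psi=\sum_{n\in\Z^2}h_ne^{in\cdot x},
\]
where $\jb n=(1+|n|^2)^{1/2}$. The complex $P(\Phi)_2$-measure of degree $2r+2$
has the formal expression
\begin{equation}\label{formal}
d\rho=Z^{-1}\exp\Big(-\frac1{r+1}\int_{\T^2}|u|^{2r+2}dx\Big)d\mu .
\end{equation}
It describes the thermal equilibrium of two Hamiltonian equations. With
$A=1-\Delta$, these are
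\begin{itemize}
\item[1.] the nonlinear Klein--Gordon equation (NLKG$_\eps$), $0<\eps\le1$:
\begin{equation}\label{KG0}
\eps^2\dt^2u_\eps-i\dt u_\eps+Au_\eps+|u_\eps|^{2r}u_\eps=0;
\end{equation}
\item[2.] the nonlinear Schr\"odinger equation (NLS):
\begin{equation}\label{NLS0}
-i\dt u_0+Au_0+|u_0|^{2r}u_0=0 .
\end{equation}
\end{itemize}
Equation \eqref{KG0} describes a charged scalar field whose rest energy has been
factored out. Indeed, if $c=1/\eps$, then $\Phi=e^{-ic^2t/2}u_\eps$ solves
\[
c^{-2}\dt^2\Phi-\Delta\Phi+\big(\tfrac{c^2}4+1\big)\Phi+|\Phi|^{2r}\Phi=0 .
\]
In terms of $p_\eps=\eps\dt u_\eps$, it conserves
$\int|p|^2+|\nabla u|^2+|u|^2+\frac1{r+1}|u|^{2r+2}$. Hence its Gibbs measure is
$\rho\otimes\mu_0$ for every $\eps$. For $\Phi$, this is a grand canonical
ensemble with chemical potential at the rest energy.

The passage from \eqref{KG0} to \eqref{NLS0} as $\eps\to0$ is the
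\emph{non-relativistic limit}. It has been studied for four decades; see
\cite{Tsu,Naj,MNO,MN,LW} on Euclidean space and \cite{Pas,Bel} on compact
domains. These works deal with data that are functions. A sample of $\rho$ lies
in $H^{-\dl}(\T^2)$ for each $\dl>0$ but not in $L^2(\T^2)$. It is thus rougher
than the scaling-critical space $H^{1-1/r}$ of \eqref{NLS0}, and both equations
have to be renormalized.

Each of the two equilibrium dynamics is understood separately. Oh and Thomann
\cite{OT2} constructed the flow for real wave and Klein--Gordon equations, and
their method applies to \eqref{KG0} for fixed $\eps$. It relies on a gain of one
derivative that disappears as $\eps\to0$. For NLS, the flow is due to Bourgain
\cite{BO96} when $r=1$ and to Deng, Nahmod, and Yue \cite{DNY1} in general. Weak
solutions had been obtained by compactness in \cite{BTT,OT1}.

Limits between such dynamics have so far been established in the presence of a
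heat bath. Fukuizumi, Hoshino, and Inui \cite{FHI} and Zine \cite{Zine1} proved
that, for a fixed positive friction, the stochastically forced wave equation
converges as $\eps\to0$ to a stochastic heat or Ginzburg--Landau equation; see
also \cite{CLL}. For $r=1$, Zine \cite{Zine2} then showed that the
Ginzburg--Landau dynamics converges to NLS when the friction vanishes. This links
the wave and Schr\"odinger models by an iterated limit, whose first step rests on
parabolic smoothing. To our knowledge, the limit between the two Hamiltonian
equations themselves has remained open, even for $r=1$. We settle it for all $r$.
Here is an informal statement; the precise one is Theorem \ref{THM:main}.

\begin{theorem}[Non-relativistic limit, formal version]\label{THM:meta}
Renormalize \eqref{KG0} and \eqref{NLS0} by Wick ordering. For
$\rho\otimes\mu_0$-almost every initial datum, $u_\eps$ converges to $u_0$ on
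every bounded time interval as $\eps\to0$. For small $\dl>0$, their distance in
$H^{-\dl}(\T^2)$ is $\eps^{\dl/2+o(1)}$.
\end{theorem}

\subsection{Renormalization and rigorous statement of the main result}
Let $\Pi_N$ be the Fourier projection onto $\{\jb n\le N\}$, and let
$\sigma_N=\sum_{\jb n\le N}\jb n^{-2}\sim\log N$. We set
\[
H_{a,b}(z;\sigma)=e^{-\sigma\partial_z\partial_{\bar z}}(z^a\bar z^b),\qquad
W_N^{a,b}(u)=H_{a,b}(\Pi_Nu;\sigma_N).
\]
For $\mu$-almost every $u$, the Wick power $W^{a,b}_N(u)$ converges along dyadic
$N$ to a distribution $W^{a,b}(u)$; see Lemma \ref{LEM:wick}. We write
$\NN=W^{r+1,r}$. Define $\rho_N$ by \eqref{formal}, with $W_N^{r+1,r+1}(u)$ in
place of $|u|^{2r+2}$. The next result goes back to Nelson; see \cite{OT1} for
the complex case.

\begin{proposition}\label{PROP:mes}
The densities $d\rho_N/d\mu$ converge in $L^q(\mu)$ for every finite $q$. The
limit measure, denoted by $\rho$ from now on, is equivalent to $\mu$.
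\end{proposition}

We take $(\phi,\psi)$ with law $\PP=\rho\otimes\mu_0$ and study
\begin{align}
\eps^2\dt^2u_\eps-i\dt u_\eps+Au_\eps+\NN(u_\eps)&=0,
&(u_\eps,\eps\dt u_\eps)|_{t=0}&=(\phi,\psi),\label{KG}\\
-i\dt u_0+Au_0+\NN(u_0)&=0,&u_0|_{t=0}&=\phi.\label{NLS}
\end{align}
The renormalization is the same for all $\eps$. We use only the following
properties of the NLS flow. (The mass term in $A$ merely multiplies the solution
by $e^{-it}$.)

\begin{proposition}[\cite{BO96,DNY1}]\label{PROP:NLS}
Almost surely, \eqref{NLS} has a distributional solution $u_0$ that belongs to
$C(\R;H^{-\dl}(\T^2))$ for all $\dl>0$. The law of $u_0(t)$ is $\rho$ for every
$t$.
\end{proposition}

For \eqref{KG} we use the first order expansion of \cite{BO96,DPD,OT2}. Let
$\Psi_\eps$ solve the linear equation with data $(\phi,\psi)$, and let
$\Xi_\eps^{a,b}(t)=W^{a,b}(\Psi_\eps(t))$ for $a\le r+1$, $b\le r$. Then
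$u_\eps=\Psi_\eps+z_\eps$, where
\begin{equation}\label{zeq}
z_\eps=-\II_\eps\FF(\Xi_\eps,z_\eps),\qquad
\FF(\Xi,z)=\sum_{j=0}^{r+1}\sum_{k=0}^r\binom{r+1}j\binom rk
\Xi^{r+1-j,r-k}z^j\bar z^k,
\end{equation}
and $\II_\eps$ is the Duhamel operator \eqref{duh}. We will see that $\Xi$ is
almost surely continuous in $(\eps,t)\in(0,1]\times\R$. Thus, outside a single
null set, \eqref{zeq} has a unique maximal solution for \emph{every} $\eps$
(Lemmas \ref{LEM:lwp} and \ref{LEM:Xi}). This defines $u_\eps$.

\begin{theorem}[Non-relativistic limit, rigorous version]\label{THM:main}
Let $r\ge1$.

\smallskip\noindent
\textup{(i) (global well-posedness and invariance)} For each $\eps\in(0,1]$, the
solution $u_\eps$ is almost surely global, and $(u_\eps,\eps\dt u_\eps)(t)$ has
law $\PP$ for every $t$.

\smallskip\noindent
\textup{(ii) (convergence)} The following holds $\PP$-almost surely. For every
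$T\ge1$ there is $\eps_0>0$ such that all the solutions $u_\eps$ with
$0<\eps\le\eps_0$ exist on $[-T,T]$, and
\[
(\eps,t)\longmapsto u_\eps(t)\quad\text{belongs to}\quad
C\big([0,\eps_0]\times[-T,T];H^{-\dl}(\T^2)\big)
\]
for all $\dl>0$. In particular, $u_\eps\to u_0$ in $C([-T,T];H^{-\dl}(\T^2))$.

\smallskip\noindent
\textup{(iii) (sharp rate)} Almost surely, for every $T\ge1$ and
$0<\dl\le\frac18$,
\[
\lim_{\eps\to0}\frac{\log\|u_\eps-u_0\|_{C([-T,T];H^{-\dl})}}{\log\eps}
=\frac\dl2 .
\]
\end{theorem}

Part (i) is a routine variant of \cite{OT2}. The new results are (ii) and (iii).

\subsection{Outline of the proof}
Our starting point is the key idea of \cite{Zine2}, which originates in
\cite{Zine1}. One regards the parameter as a second time variable and constructs
the stochastic objects jointly in both variables by Kolmogorov's criterion. The
limit then becomes a statement about the continuity of one solution of an
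enhanced equation. Invariance of the measure is available for countably many
values of the parameter at once, and the other values are reached pathwise.

In \cite{Zine2}, the enhanced equation is solved by a contraction that is uniform
in the parameter. For $r\ge2$, the first order expansion does not lead to such a
contraction even at $\eps=0$; this is why \cite{DNY1} needs random averaging
operators. We proceed instead in three steps.

\smallskip
(a) \emph{A closed equation for the low frequencies.} For $K\le\eps^{-1/2}$, we
show that $\Pi_Ku_\eps$ solves the Galerkin truncation of NLS up to an error of
size $K^{-1/7}+\eps^2K^4$ (Lemma \ref{LEM:low}). Over a short time the solution is
nearly free. The time average of the truncation error is therefore close to a
polynomial in the field at one instant, whose law is known. Turning invariance
into space-time bounds is classical \cite{BO94,BTT}. Here we use it to capture
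dispersive cancellations as well.

\smallskip
(b) \emph{Stability around the limit.} By the same averaging, the linearization
of the truncated NLS around $\Pi_Ku_0$ grows by at most $K^{o(1)}$
(Proposition \ref{PROP:U}). This uses the gauge transform of \cite{BO96,DNY1} and,
as in \cite{Zine2}, the random tensor estimate of \cite{DNY2}. Steps (a) and (b)
give the convergence for each fixed $\eps$, outside an event of probability
$\exp(-\eps^{-a})$.

\smallskip
(c) \emph{Propagation in $\eps$.} We prove that the linearized Klein--Gordon flow
grows by at most $\exp(\eps^{-\theta})$ for every $\theta>0$, outside an event
that does not depend on $\theta$. The main input is a Strichartz estimate that is
almost uniform in $\eps$, which we deduce from decoupling \cite{BD}. A good value
of $\eps$ thus controls an interval of length $\exp(-\eps^{-\theta})$. Since we
may take $\theta<a$, a union bound over a net covers all small $\eps$.

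\subsection{Further remarks}

\begin{remark}
The exponent $\dl/2$ comes from the relativistic correction
$-\eps^2\jb n^4$ to the dispersion relation, which becomes visible at
$|n|\sim\eps^{-1/2}$. We have not optimized the range $\dl\le\frac18$. For larger
$\dl$, our upper and lower bounds do not match.
\end{remark}

\begin{remark}
The proof applies to any process with the properties in Proposition
\ref{PROP:NLS}, on any probability space; it suffices to add an independent
$\psi$. Such a process is the limit of $u_\eps$, and so it is the solution of
\cite{BO96,DNY1}. This identifies the weak solutions of \cite{BTT,OT1} on $\T^2$.
\end{remark}

\begin{remark}
We do not claim that the solutions are global for all $\eps\in(0,1]$ on one event
of full probability. The threshold $\eps_0$ in (ii) depends on the data and on
$T$.
\end{remark}

\section{Notations, function spaces and basic lemmas}

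\subsection{Notations}
The map $u(t)\mapsto\bar u(-t)$ preserves both equations and the law of the data.
We therefore fix $T\ge1$, work on $[0,T]$, and abbreviate $C([0,T];X)$ and
$L^m([0,T];X)$ to $C_TX$ and $L^m_TX$. Implicit constants may depend on $r$, $T$,
and the small exponents $\dl,\theta,\kk$. They do not depend on $\eps$ or on the
frequency scales. A letter $C$ in an exponent depends only on $r$ and may change
from line to line. We write $z^+=z$, $z^-=\bar z$, and $S(t)=e^{-itA}$. The scale
$K$ is always large, and $\Ld=\log K$.

\subsection{Function spaces}
Let $\CC^\alpha$ be the closure of the smooth functions in
$B^\alpha_{\infty,\infty}(\T^2)$. Put $\beta=\frac1{20r}$ and $s=1-3\beta$. We
recall the standard product estimates
\begin{equation}\label{prod}
\|fg\|_{H^{-2\beta}}\les\|f\|_{\CC^{-\beta}}\|g\|_{H^{2\beta}},\qquad
\|z_1\cdots z_k\|_{H^{2\beta}}\les\prod_{j=1}^k\|z_j\|_{H^s}
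\quad(k\le2r+1),
\end{equation}
and Bourgain's Strichartz estimate \cite{BO93}: for every $\theta>0$,
\begin{equation}\label{L4}
\|S(t)\Pi_Kf\|_{L^4([0,T]\times\T^2)}\les K^\theta\|f\|_{L^2}.
\end{equation}

\subsection{Tools from stochastic analysis}
For a polynomial $Q$ in the variables $g_n,\bar g_n$, let
$\wick Q=\exp(-\sum_n\partial_{g_n}\partial_{\bar g_n})Q$. This operation commutes
with differentiation and with the rotations $g_n\mapsto e^{i\theta_n}g_n$, and
$W_N^{a,b}(\phi)=\wick{(\Pi_N\phi)^a(\cj{\Pi_N\phi})^b}$. For signs $\iota_j$,
coefficients in a Hilbert space, and $q\ge2$, hypercontractivity gives
\begin{equation}\label{chaos}
\Big\|\sum a_{n_1\dots n_k}\wick{g_{n_1}^{\iota_1}\cdots g_{n_k}^{\iota_k}}
\Big\|_{L^q(\mu)}\les_k q^{k/2}\Big(\sum\|a_{n_1\dots n_k}\|^2\Big)^{1/2}.
\end{equation}
By Proposition \ref{PROP:mes} and the Cauchy--Schwarz inequality,
\begin{equation}\label{transfer}
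\|X\|_{L^q(\PP)}\les\|X\|_{L^{2q}(\mu\otimes\mu_0)}
\quad\text{uniformly in }q\ge1 .
\end{equation}

Given $K$, a random variable $X\ge0$, and a number $Y$, we write
\[
X\preceq Y\qquad\text{if}\qquad
\|X\|_{L^q(\PP)}\les q^CY\quad\text{for all }q\ge\Ld .
\]
This relation absorbs powers of $\Ld$. It is stable under products, under time
averages, and under maxima of $K^C$ variables. We say that events $\EE_\eps$ have
\emph{overwhelming probability} if there is $a>0$ such that
$\PP(\EE_\eps^c)\le\exp(-\eps^{-a})$ for all small $\eps$. By Markov's inequality,
$X\preceq Y$ has two consequences:
\begin{itemize}
\item[(M1)] $X\le\Ld^CY$ outside an event of probability $1/K$;
\item[(M2)] if $K\le1/\eps$ and $\kk>0$, then $X\le\eps^{-\kk}Y$ with
overwhelming probability.
\end{itemize}

\begin{lemma}\label{LEM:sup}
Let $f$ be an absolutely continuous process with values in a normed space. Let
$D\ge1$, and suppose that $\|f(t)\|_{L^q(\PP)}\le Y$ and
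$\|f'(t)\|_{L^q(\PP)}\le DY$ for all $t\in[0,T]$. Then
$\big\|\sup_{t\le T}\|f(t)\|\big\|_{L^q(\PP)}\les D^{1/q}Y$.
\end{lemma}

\begin{proof}
On an interval of length $1/D$, the supremum has $L^q$ norm at most $2Y$. Sum the
$q$-th powers over $O(D)$ intervals.
\end{proof}

\section{Deterministic estimates}

\subsection{The Duhamel operator}
Introduce the Fourier multipliers
\[
J=(1+4\eps^2A)^{1/2},\qquad\omega_\pm=\frac{-1\pm J}{2\eps^2}.
\]
The symbols $\omega_\pm$ are the roots of $\eps^2\omega^2+\omega=A$. In particular,
$\omega_+=2A/(1+J)$ lies between $0$ and $A$, and it equals $A$ when $\eps=0$. The
solution of $\eps^2\dt^2z-i\dt z+Az=F$ with zero data is
\begin{equation}\label{duh}
\II_\eps F=i(w_+-w_-),\qquad
w_\pm(t)=\int_0^te^{-i(t-t')\omega_\pm}J^{-1}F(t')\,dt'.
\end{equation}
The symbols $e^{-it\omega_\pm}J^{-1}$ are $O(\eps^{-1}\jb n^{-1})$, and their
derivatives in $\eps$ are $O(\eps^{-3})$. Hence, for
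$\eps/2\le\wt\eps\le2\eps$,
\begin{equation}\label{duh2}
\begin{split}
\|\II_\eps F\|_{C_TH^{1-2\beta}}&\les\eps^{-1}\|F\|_{L^1_TH^{-2\beta}},\\
\|(\II_\eps-\II_{\wt\eps})F\|_{C_TH^s}
&\les\eps^{-3}|\eps-\wt\eps|^\beta\|F\|_{L^1_TH^{-2\beta}}.
\end{split}
\end{equation}
The contraction principle, \eqref{prod}, and \eqref{duh2} give the local theory.

\begin{lemma}\label{LEM:lwp}
Let $\eps\in(0,1]$, and let $\Xi$ be continuous in time with values in
$\CC^{-\beta}$. The equation $z=-\II_\eps\FF(\Xi,z)$ has a unique maximal solution
that is continuous in $H^s$. If its lifespan is finite, its norm is unbounded. On
compact subintervals of the lifespan, it depends continuously on $(\eps,\Xi)$.
\end{lemma}

\subsection{An almost uniform Strichartz estimate}
Let $\ell=\frac{40}{19}$, so that $\frac1{\ell'}-\frac1\ell=\frac1{20}$.

\begin{lemma}\label{LEM:Str}
For every $\theta>0$,
\[
\|J^{-1/2}e^{-it\omega_\pm}f\|_{L^\ell([0,T]\times\T^2)}
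\les\eps^{-\theta}\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 2.2]{BD}. If $\Gamma$ is a
$\lambda$-separated subset of $\{(\xi,\jb\xi):|\xi|\le1\}$ and $\mathcal B$ is a
ball in $\R^3$ of radius at least $\lambda^{-2}$, then
\begin{equation}\label{BD}
\Big(\frac1{|\mathcal B|}\int_{\mathcal B}
\Big|\sum_{\zeta\in\Gamma}a_\zeta e^{i\zeta\cdot X}\Big|^4dX\Big)^{1/4}
\les\lambda^{-\theta}\|a\|_{\ell^2}.
\end{equation}
Write $J(n)=m\jb{\xi_n}$, where $m=\sqrt{1+4\eps^2}$ and $\xi_n=2\eps n/m$. Up to
a factor of modulus one, $e^{-it\omega_\pm}f$ is an exponential sum with
frequencies $\zeta_n=(\xi_n,\jb{\xi_n})$, in the variable
$X=(\frac{mx}{2\eps},\mp\frac{mt}{2\eps^2})$. By periodicity in $x$, the mean of
its fourth power over $[0,T]\times\T^2$ is bounded by a multiple of the mean over
a cube of side $\sim\eps^{-2}$ in $X$.

Suppose that $\widehat f$ is supported where $J\sim D$, with $D\ge1$ dyadic. Cut
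this region into $O(D^4)$ pieces in which $\xi_n$ stays within $c_0/D$ of a point
$\xi_*$. The Lorentz boost taking $(\xi_*,\jb{\xi_*})$ to $(0,1)$ preserves the
hyperboloid and has determinant one. The boost and its inverse have norm $O(D)$.
For small $c_0$, it maps the points $\zeta_n$ of the piece to a set $\Gamma$ as
above, with $\lambda\sim\eps/D$. The dual change of variables maps the cube into a
ball of radius $\sim D^2\eps^{-2}$, whose volume is $O(D^6)$ times that of the
cube. By \eqref{BD}, each piece obeys an $L^4$ bound with constant
$D^{3/2}(D/\eps)^\theta$. Summing over the pieces costs $D^2$. For
$\theta\le\frac12$, this gives
\[
\|e^{-it\omega_\pm}f\|_{L^4([0,T]\times\T^2)}\les D^4\eps^{-\theta}\|f\|_{L^2}.
\]
Interpolation with the trivial $L^2$ bound yields the constant
$D^{2/5}\eps^{-\theta}$ in $L^\ell$. The factor $J^{-1/2}$ makes the sum over $D$
converge.
\end{proof}

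\subsection{The linear equation with rough potentials}

\begin{lemma}\label{LEM:pot}
Let $\theta>0$, and let $\eps$ be small depending on $\theta$. For $j=1,2$, let
$V_j=V_j'+V_j''$ satisfy
\[
\|V_j\|_{L^1_T\CC^{-\beta}}\le\eps^{-1},\qquad
\|V_j'\|_{L^{20}([0,T]\times\T^2)}\le\eps^{-\theta},\qquad
\|V_j''\|_{L^1_T\CC^{-\beta}}\le\eps^2 .
\]
If $t_0\le T$ and $w,g\in C([0,t_0];H^s)$ satisfy
$w=g-\II_\eps(V_1w+V_2\bar w)$, then
\[
\|w\|_{C([0,t_0];H^s)}\le\exp(\eps^{-70\theta})\|g\|_{C([0,t_0];H^s)}.
\]
\end{lemma}

\begin{proof}
Let $F=V_1w+V_2\bar w$, and define $w_\pm$ by \eqref{duh}. For an interval
$I=[t_1,t_2]\subset[0,t_0]$, put
\[
Y(I)=\sum_\pm\Big(\|J^{1/2}w_\pm\|_{L^\infty(I;L^2)}
+\eps^\theta\|w_\pm\|_{L^\ell(I\times\T^2)}\Big).
\]
Write $F=F'+F''$, where $F'=V_1'(w-g)+V_2'\cj{(w-g)}$. Since $\ell'<\ell$,
Lemma \ref{LEM:Str}, its dual, and the Christ--Kiselev lemma \cite{CK} give
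\[
Y(I)\les\sum_\pm\|J^{1/2}w_\pm(t_1)\|_{L^2}
+\eps^{-\theta}\|F'\|_{L^{\ell'}(I\times\T^2)}
+\|J^{-1/2}F''\|_{L^1(I;L^2)}.
\]
Recall that $w-g=-i(w_+-w_-)$. By H\"older's inequality, the second term is
$\les\eps^{-2\theta}\max_j\|V_j'\|_{L^{20}(I\times\T^2)}Y(I)$. By \eqref{prod} and
$J\ge2\eps\jb n$, the third is $\les\eps Y(I)+\eps^{-3/2}\|g\|_{CH^s}$.

We can divide $[0,t_0]$ into $O(\eps^{-60\theta})$ intervals on which the terms
containing $Y(I)$ are absorbed. Iteration gives
$\|w\|_{CH^{1/2}}\le\exp(\eps^{-65\theta})\|g\|_{CH^s}$. Finally, \eqref{prod} and
\eqref{duh2} give $\|w-g\|_{CH^s}\les\eps^{-2}\|w\|_{CH^{1/2}}$.
\end{proof}

\section{Counting estimates}

For $0<\tau\le1$, let $\chi_\tau(m)=\frac1\tau\int_0^\tau e^{itm}dt$. By Parseval's
identity, $\sum_{m\in\Z}|\chi_\tau(m)|^2\les\tau^{-1}$.

\begin{lemma}\label{LEM:count}
Let $\Omega:\Z^2\to\Z$ be a non-constant polynomial of degree at most two. For
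$L\ge1$, uniformly in $\Omega$,
\[
\sum_{\jb x>L}\jb x^{-2}|\chi_\tau(\Omega(x))|^2\les(\tau L)^{-1}.
\]
\end{lemma}

\begin{proof}
A level set of $\Omega$ contains $O(M)$ lattice points with $|x|\le M$. Sum over
the levels and then over dyadic $M\gtrsim L$.
\end{proof}

Fix signs $\iota_0,\dots,\iota_k$. Consider frequencies $n,n_0,\dots,n_k$ with
$\jb n,\jb{n_j}\le K$ and $n=\sum_{j=0}^k\iota_jn_j$. On this set, let
\begin{equation}\label{tensor}
\begin{gathered}
\Omega=\jb n^2-\sum_{j=0}^k\iota_j\jb{n_j}^2,\qquad
\mathfrak h=\chi_\tau(\Omega)\prod_{j=1}^k\jb{n_j}^{-1},\\
\mathfrak c=1-\#\{0\le j\le k:\iota_j=+,\ n_j=n\},
\end{gathered}
\end{equation}
and let $\mathfrak h=0$ elsewhere. Fix $L\ge2$. An index $j\ge1$ is \emph{high} if
$\jb{n_j}>L$. It is \emph{paired with the input} if $\iota_j=-\iota_0$ and
$n_j=n_0$, and \emph{paired with the output} if $\iota_j=+$ and $n_j=n$. A
configuration is \emph{exceptional} if it has no high index, or if it has exactly
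one high index and that index is paired with the input. For
$B\subset\{1,\dots,k\}$, we denote by $\|\cdot\|_B$ the norm of a tensor as an
operator from $\ell^2_{n_0,(n_j)_{j\in B}}$ to $\ell^2_{n,(n_j)_{j\notin B}}$.

\begin{lemma}[Tensor bounds]\label{LEM:tensor}
Let $\mathfrak h'$ be the restriction of $\mathfrak c\,\mathfrak h$ to the
configurations that are not exceptional. Then
\begin{align}
\max_B\|\mathfrak h'\|_B^2&\les\Ld^k(\tau L)^{-1},\label{t1}\\
\sup_n\sum_{n_0,\dots,n_k}|\mathfrak h|^2
&\les\Ld^k(\tau L)^{-1}+\Ld(\log L)^k.\label{t2}
\end{align}
\end{lemma}

\begin{proof}
Fix $B$. On the support of the tensor,
\[
\iota_0n_0+\sum_{j\in B}\iota_jn_j=n-\sum_{j\notin B}\iota_jn_j=:P .
\]
The operator is a direct sum over $P$, and we bound each block by its
Hilbert--Schmidt norm. We must thus estimate
$\sum_{n_1,\dots,n_k}|\mathfrak h'|^2$ with $P$ fixed, in which case $n_0$ and $n$
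are determined.

We claim that one of the following holds on the support of $\mathfrak h'$:
\begin{itemize}
\item[(1)] a high index $j$ is paired with neither the input nor the output;
\item[(2)] a high index $j$ satisfies $n_j=n_i$ for some $i\ge1$, $i\ne j$;
\item[(3)] a high index $j$ satisfies $n_j=n_0=n$.
\end{itemize}
Indeed, suppose that (1) and (2) fail. If a high index is paired with the output,
then $\mathfrak c\ne0$ forces a second index to have frequency $n$. That index
must be $0$, which gives (3). Otherwise all the high indices are paired with the
input. Then there is at most one of them, and the configuration is exceptional.

In each case, we first sum over $x=n_j$, keeping the other $n_i$, $i\ge1$, fixed.
If $j\in B$, then $n$ and $\iota_0n_0+\iota_jx$ are fixed, and $\Omega$ is constant
in $x$ only if $j$ is paired with the input. If $j\notin B$, then $n_0$ and
$n-\iota_jx$ are fixed, and $\Omega$ is constant only if $j$ is paired with the
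output. In case (1), Lemma \ref{LEM:count} therefore bounds the sum over $x$ by
$(\tau L)^{-1}$. In cases (2) and (3), $x$ is determined, and its weight is at most
$L^{-2}$. Each remaining sum is $O(\Ld)$. This proves \eqref{t1}.

For \eqref{t2}, we argue in the same way with $B=\{1,\dots,k\}$. A high index that
is not paired with the input gives $(\tau L)^{-1}$, and two high indices with the
same frequency give $L^{-2}$. In the other configurations at most one index is
high, and they contribute $O(\Ld(\log L)^k)$.
\end{proof}

\section{Regularities of the stochastic terms}

\subsection{Basic stochastic terms}

\begin{lemma}\label{LEM:wick}
Let $a+b\le2r+1$, $q\ge2$, $0<\dl\le1$, $2\le M\le N$, and $2\le m<\infty$. Under
either $\mu$ or $\rho$,
\begin{align}
\big\|\|W^{a,b}\|_{\CC^{-\dl}}\big\|_{L^q}
+N^{\dl/2}\big\|\|W^{a,b}-W_N^{a,b}\|_{\CC^{-\dl}}\big\|_{L^q}
&\les q^C,\label{w1}\\
\big\|\|\Pi_M(W^{a,b}-W_N^{a,b})\|_{L^2}\big\|_{L^q}
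&\les(q+\log N)^CM/N,\label{w2}\\
\Big\|\sup_{|t|\le1}\|S(t)\Pi_NW^{a,b}\|_{L^\infty}\Big\|_{L^q}
&\les(q+\log N)^C,\label{w3}\\
\big\|\|(\Pi_N-\Pi_M)\phi\|_{L^m}\big\|_{L^q}
&\les_m\sqrt{\log N}+\sqrt q\,M^{-2/m}.\label{w4}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{transfer}, it is enough to consider $\mu$. The $k$-fold convolution of
$\jb n^{-2}$ is $O(\jb n^{-2}\log^{k-1}(2+|n|))$. It follows that, for $N'>N$,
\[
\E\big|\widehat{(W_{N'}^{a,b}-W_N^{a,b})}(n)\big|^2
\les(N+|n|)^{-2}\log^C(N+|n|),
\]
and distinct Fourier coefficients are orthogonal. Together with \eqref{chaos} and
the Besov embedding, this gives the convergence of $W_N^{a,b}$, as well as
\eqref{w1} and \eqref{w2}. It also shows that $S(t)\Pi_NW^{a,b}(x)$ has variance
$O(\log^CN)$. Bernstein's inequality and Lemma \ref{LEM:sup}, used with the
exponent $q+\log N$, give \eqref{w3}.

The variable in \eqref{w4} has mean $O(\sqrt{\log N})$. By Sobolev's inequality, it
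is a Lipschitz function of $(g_n)\in\ell^2$ with constant $O(M^{-2/m})$. Gaussian
concentration concludes the proof.
\end{proof}

We next construct the enhanced data, with $\eps$ playing the role of a time
variable as in \cite{Zine1,Zine2}. Let
$\Xi_{\eps,N}^{a,b}=W_N^{a,b}(\Psi_\eps)$.

\begin{lemma}\label{LEM:Xi}
Let $0<\dl\le1$. Almost surely, $\Xi_{\eps,N}(t)$ converges in $\CC^{-\dl}$ along
dyadic $N$, locally uniformly in $(\eps,t)\in(0,1]\times\R$. Moreover, there are
$\alpha>0$ and an almost surely finite $Y$ such that, whenever
$\eps/2\le\wt\eps\le2\eps$,
\[
\|\Xi_\eps\|_{C_T\CC^{-\dl}}\le Y\eps^{-C},\qquad
\|\Xi_\eps-\Xi_{\wt\eps}\|_{C_T\CC^{-\dl}}\le Y\eps^{-C}|\eps-\wt\eps|^\alpha .
\]
\end{lemma}

\begin{proof}
We may work under $\mu\otimes\mu_0$. The linear flow acts unitarily on each pair
$(g_n,h_n)$, so $\Psi_\eps(t)$ has law $\mu$. By \eqref{w1}, the difference
$\Xi_{\eps,2N}(t)-\Xi_{\eps,N}(t)$ has moments $O(N^{-\dl/2})$ in $\CC^{-\dl}$. By
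the explicit form of the linear flow, its derivatives in $(\eps,t)$ have moments
$O((N/\eps)^C)$. Interpolating, its increments over a distance $h$ have moments
$O(N^{-\dl/4}\eps^{-C}h^{2\alpha})$ for some $\alpha>0$.

We apply Kolmogorov's criterion on the rectangles
$(2^{-k-2}\le\eps\le2^{-k+1})\times[-T,T]$. We then sum over $N$ and $k$, at the
price of one more power of $\eps^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(i)}]
Fix $\eps$. In \eqref{KG}, replace $\NN$ by $\Pi_NW_N^{r+1,r}$. The resulting
solution $u^N=\Psi_\eps+z^N$ is global, by conservation of the truncated energy.
The flow preserves $\rho_N\otimes\mu_0$ by Liouville's theorem, and
$z^N=-\II_\eps\Pi_N\FF(\Xi_{\eps,N},z^N)$. By \eqref{duh2},
\[
\|z^N\|_{C_TH^s}\les\eps^{-1}\int_0^T\|W_N^{r+1,r}(u^N(t))\|_{H^{-2\beta}}dt .
\]
By invariance and \eqref{w1}, the right-hand side has bounded expectation under
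$\rho_N\otimes\mu_0$. Since $\rho_N\to\rho$ in total variation, it is bounded in
probability under $\PP$. Hence $\liminf_N\|z^N\|_{C_TH^s}<\infty$ almost surely,
along dyadic $N$.

On the other hand, $\Pi_N$ tends to the identity in operator norm from
$H^{1-2\beta}$ to $H^s$. By Lemma \ref{LEM:Xi} and the local theory,
$z^N\to z_\eps$ on compact subintervals of the lifespan of $z_\eps$. Thus $z_\eps$
does not blow up. The time derivatives converge as well, and invariance passes to
the limit.
\end{proof}

Letting $N\to\infty$ in the binomial formula for $H_{a,b}$, we find that, almost
surely and for almost every $t$,
\begin{equation}\label{ident}
\begin{split}
\FF(\Xi_\eps,z_\eps)&=\NN(u_\eps),\\
D_z\FF(\Xi_\eps,z_\eps)w
&=(r+1)W^{r,r}(u_\eps)w+rW^{r+1,r-1}(u_\eps)\bar w\qquad(w\in H^s).
\end{split}
\end{equation}

\subsection{The equation for the low frequencies}
For $v\in\Pi_KL^2$, let $F_K(v)=\Pi_KH_{r+1,r}(v;\sigma_K)$.

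\begin{lemma}\label{LEM:low}
Suppose that $\eps=0$ or that $\eps^{-2/5}\le K\le\eps^{-1/2}$. Let
$v=\Pi_Ku_\eps$, and define $e$ by
\begin{equation}\label{low}
v(t)=S(t)\Pi_K\phi
-i\int_0^tS(t-t')\big(F_K(v)-\eps^2\omega_+^2v\big)(t')\,dt'+e(t).
\end{equation}
Then $\|v\|_{C_TL^\infty}\preceq1$ and $\|e\|_{C_TL^2}\preceq K^{-1/7}$.
\end{lemma}

\begin{proof}
Write $u=u_\eps$ and $p=\eps\dt u$, and set $N=K^{8/7}$ and $\tau=K^{-5/7}$. We
use invariance and Lemma \ref{LEM:wick} throughout. By the equation, the time
derivatives of $\Pi_Nu$ and $\Pi_Np$ are $\preceq K^C$. Hence \eqref{w3} and Lemma
\ref{LEM:sup} give the bound on $v$.

\smallskip\noindent
$\bullet$ \textbf{Step 1: removal of the fast oscillation.}
Let $y=J^{-1}(\frac{1+J}2u+i\eps p)$, so that $y=u$ when $\eps=0$. A direct
computation gives
\begin{equation}\label{yeq}
i\dt y=\omega_+y+J^{-1}\NN(u)=Ay-\eps^2\omega_+^2y+J^{-1}\NN(u).
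\end{equation}
Since $0\le J-1\le2\eps^2A$, we have
$\|\Pi_M(y-u)\|_{C_TL^2}\preceq\eps M$ for $M\in\{K,N\}$. Recall that
$\eps\le K^{-2}$. Comparing the Duhamel form of \eqref{yeq} with \eqref{low}, we
see that, up to terms $\preceq K^{-1}$,
\[
e(t)=-i\int_0^tS(t-t')\Pi_K\big(\NN(u)-W_K^{r+1,r}(u)\big)(t')\,dt'.
\]
By \eqref{w2}, replacing $\NN$ with $W_N^{r+1,r}$ costs $K/N=K^{-1/7}$. It remains
to estimate the Duhamel integral of
$E(u)=\Pi_K(W_N^{r+1,r}(u)-W_K^{r+1,r}(u))$.

\smallskip\noindent
$\bullet$ \textbf{Step 2: reduction to a fixed time.}
For $0\le t'\le\tau$, \eqref{yeq} gives
\[
\|\Pi_N(u(t+t')-S(t')u(t))\|_{L^2}
\preceq\eps N+\tau(1+\eps^2N^4)\les K^{-1/7}.
\]
By \eqref{w3}, the projections $\Pi_K$ and $\Pi_N$ of both $u(t+t')$ and
$S(t')u(t)$ are $\preceq1$ in $L^\infty$. Therefore
\[
\|E(u(t+t'))-E(S(t')u(t))\|_{L^2}\preceq K^{-1/7}.
\]
Divide $[0,T]$ into intervals of length $\tau$. An incomplete interval contributes
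$\preceq\tau$, uniformly in its position. By invariance, it now suffices to prove
that
\[
\|\cj E(\phi)\|_{L^2}\preceq K^{-1/7},\qquad
\cj E(\phi)=\frac1\tau\int_0^\tau S(-t')E(S(t')\phi)\,dt'.
\]

\smallskip\noindent
$\bullet$ \textbf{Step 3: the averaged error.}
Under $\mu$, $\cj E$ is a Wick polynomial of degree $2r+1$. The sum of the squared
norms of its coefficients is
\[
\sum|\chi_\tau(\Omega)|^2\prod_{j=0}^{2r}\jb{n_j}^{-2}.
\]
Here $n=\sum\iota_jn_j$ and $\Omega$ are as in \eqref{tensor}, and the sum is
restricted to $\jb n\le K<\max_j\jb{n_j}\le N$. Choose $j$ with $\jb{n_j}>K$, and
sum first over $n_j$. Since $n\ne n_j$, the phase $\Omega$ is not constant in
$n_j$. By Lemma \ref{LEM:count}, the whole sum is
$\les\Ld^{2r}(\tau K)^{-1}=\Ld^{2r}K^{-2/7}$. We conclude by \eqref{chaos} and
\eqref{transfer}.
\end{proof}

\subsection{Linear random operators}
Following \cite{BO96,DNY1}, we separate a real multiple of $v$ from the
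nonlinearity. For $v\in\Pi_KL^2$, let
\[
\vartheta_K(v)=(r+1)\int_{\T^2}H_{r,r}(v;\sigma_K)\,dx\in\R,\qquad
G_K(v)=F_K(v)-\vartheta_K(v)v .
\]
Let $\LL(v)$ be the derivative of $G_K$ at $v$. It is a real-linear operator on
$\Pi_KL^2$, and $\|\cdot\|$ denotes the operator norm. Note that
$G_K(e^{i\Theta}v)=e^{i\Theta}G_K(v)$ for $\Theta\in\R$. If $R\ge1$ bounds
$\sigma_K$, $\|v\|_{L^\infty}$, and $\|v'\|_{L^\infty}$, then Taylor's formula gives
\begin{equation}\label{taylor}
\begin{gathered}
|\vartheta_K(v)|+\|\LL(v)\|\les R^C,\qquad
\|\LL(v)-\LL(v')\|\les R^C\|v-v'\|_{L^\infty},\\
|\vartheta_K(v)-\vartheta_K(v')|+\|F_K(v)-F_K(v')\|_{L^2}
\les R^C\|v-v'\|_{L^2},\\
\|G_K(v')-G_K(v)-\LL(v)(v'-v)\|_{L^2}\les R^C\|v'-v\|_{L^4}^2 .
\end{gathered}
\end{equation}
For a typical $v$, this bounds $\|\LL(v)\|$ by $\Ld^C$, which is too large for
Gronwall's inequality. We need a power of $\Ld$ smaller than one. It is provided
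by the time average
\[
\cj\LL(v)=\frac1\tau\int_0^\tau S(-t)\LL(S(t)v)S(t)\,dt .
\]

\begin{proposition}\label{PROP:avg}
Fix $b\ge0$ and $q<\infty$, and let $\tau=\Ld^{-b}$. Then
\[
\big\|\|\cj\LL(\Pi_K\phi)\|\big\|_{L^q(\PP)}\les_{b,q}\Ld^{3/5}.
\]
\end{proposition}

\begin{proof}
By \eqref{transfer}, we may work under $\mu$. Let $v=\Pi_K\phi$ and
$L=\tau^{-1}\Ld^{4r}$. For a polynomial $Q$, we have
$\wick{g_nQ}=g_n\wick Q-\wick{\partial_{\bar g_n}Q}$. This gives
\begin{equation}\label{Gsplit}
G_K(v)=\wick{\Pi_K(|v|^{2r}v)-(r+1)v\textstyle\int|v|^{2r}}
-r(r+1)A^{-1}\Pi_K\wick{|v|^{2r-2}v}.
\end{equation}

Consider the first term. Before Wick ordering, its $n$-th Fourier coefficient is
$\sum\mathfrak c\prod_{j=0}^{2r}\widehat v(n_j)^{\iota_j}$, where $r+1$ of the
signs are positive and $\mathfrak c$ is as in \eqref{tensor}. Its derivative in a
direction $w$ is a sum of $2r+1$ terms. In each of them we give the index $0$ to
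the slot occupied by $w$. After averaging, such a term acts on
$\widehat w(n_0)^{\iota_0}$ through the matrix
\[
\mathsf M_{nn_0}=\sum_{n_1,\dots,n_{2r}}\mathfrak c\,\mathfrak h\,
\wick{g_{n_1}^{\iota_1}\cdots g_{n_{2r}}^{\iota_{2r}}}.
\]
We split the sum into three parts.

\smallskip\noindent
$\bullet$ \textbf{Case (i): no high index.}
The summand $1$ in $\mathfrak c$ produces an average of operators, each of which
is multiplication by a Wick power of $S(t)\Pi_L\phi$ composed with contractions.
The summand $-\ind_{n_0=n}$, present when $\iota_0=+$, produces a multiple of the
identity. Its coefficient is a space-time average of such a Wick power. By
\eqref{w3}, both have moments $O(\log^CL)$. For a summand $-\ind_{n_j=n}$ with
$j\ge1$, both $n$ and $n_0$ are determined by $n_1,\dots,n_{2r}$. By
\eqref{chaos}, the Hilbert--Schmidt norm then has moments $O(\log^rL)$.

\smallskip\noindent
$\bullet$ \textbf{Case (ii): one high index, paired with the input.}
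Again $n$ and $n_0$ are determined by $n_1,\dots,n_{2r}$. The Hilbert--Schmidt norm
has moments $O(\Ld^{1/2}\log^rL)$.

\smallskip\noindent
$\bullet$ \textbf{Case (iii): configurations that are not exceptional.}
By \eqref{t1} and Lemma \ref{LEM:RT}, the operator norm is bounded in $L^\Ld(\mu)$
by a multiple of $\Ld^r\cdot\Ld^r(\tau L)^{-1/2}=1$.

\smallskip
The last term of \eqref{Gsplit} leads to matrices with kernel
$\jb n^{-2}\mathfrak h$ and $k=2r-2$. Since $\sum\jb n^{-4}<\infty$, \eqref{t2} and
\eqref{chaos} show that their Hilbert--Schmidt norms have moments
$O(\Ld^{1/2}\log^CL)$. As $\log L\les\log\Ld$, the proof is complete.
\end{proof}

Now let $v_0=\Pi_Ku_0$, and let $e_0$ be its error term in \eqref{low}. Put
\[
\Theta_0(t)=\int_0^t\vartheta_K(v_0)\,dt',\qquad\wt v_0=e^{i\Theta_0}v_0 .
\]
Let $U(t,t')$ be the propagator of $i\dt w=Aw+\LL(\wt v_0(t))w$ on $\Pi_KL^2$.

\begin{proposition}\label{PROP:U}
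Almost surely, for all sufficiently large dyadic $K$,
\[
\|v_0\|_{C_TL^\infty}\le\Ld^C,\qquad\|e_0\|_{C_TL^2}\le\Ld^CK^{-1/7},\qquad
\sup_{0\le t'\le t\le T}\|U(t,t')\|\le\exp(\Ld^{3/4}).
\]
\end{proposition}

\begin{proof}
The first two bounds follow from Lemma \ref{LEM:low}, (M1), and the
Borel--Cantelli lemma. For the third, let $\tau=\Ld^{-b}$ and $t_j=j\tau$, with $b$
to be chosen. By Duhamel's formula for \eqref{NLS}, invariance, and \eqref{w3},
\[
\max_{t_j\le T}\,\sup_{0\le t\le\tau}
\|v_0(t_j+t)-S(t)v_0(t_j)\|_{L^\infty}\preceq\tau .
\]
Thus, almost surely for large dyadic $K$, this quantity is at most $\tau\Ld^C$,
where $C$ does not depend on $b$. Since $|\Theta_0'|\les\Ld^C$, the same is true
for $\wt v_0$. By \eqref{taylor}, the Dyson expansion of the propagator gives
\[
S(-\tau)U(t_{j+1},t_j)
=\mathrm{Id}-i\tau\cj\LL(\wt v_0(t_j))+O(\tau^2\Ld^{C_0})
\]
with $C_0=C_0(r)$. Take $b=C_0$, enlarging $C_0$ if necessary so that $U$ is bounded
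on intervals of length at most $\tau$. The norm of $\cj\LL(v)$ is unchanged when $v$
is multiplied by a phase. Therefore
\[
\log\|U(t,t')\|\le O(1)+\sum_{t_j\le T}\tau\|\cj\LL(v_0(t_j))\|.
\]
By invariance and Proposition \ref{PROP:avg} with $q=20$, the last sum exceeds
$\Ld^{7/10}$ with probability $O(\Ld^{-2})$. These probabilities are summable over
dyadic $K$.
\end{proof}

\section{Proof of Theorem \ref{THM:main}}

It remains to prove (ii) and (iii). Given $0<\kk\le\frac1{300}$, let $K_0$ and
$K_1$ be the dyadic numbers such that
\[
K_0\le\eps^{-14/29}<2K_0,\qquad K_1\le\eps^{-1/2+\kk}<2K_1 .
\]
For $K_0\le K\le K_1$, we have
\begin{equation}\label{range}
K^{-1/7}\les\eps^2K^4\le\eps^{4\kk}.
\end{equation}

\subsection{Comparison for a fixed value of the parameter}

\begin{proposition}\label{PROP:comp}
There are events $\EE_\eps^\kk$ of overwhelming probability and an almost surely
positive random variable $\eps_\kk$ with the following property. If
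$\eps\le\eps_\kk$ and $\EE_\eps^\kk$ occurs, then
\begin{align}
\|\Pi_K(u_\eps-u_0)\|_{C_TL^2}&\le\eps^{2-\kk}K^4
\quad\text{for all dyadic }K\in[K_0,K_1],\label{up}\\
\|\Pi_{K_1}(u_\eps-u_0)\|_{C_TL^2}&\ge\eps^{6\kk},\label{down}\\
\|u_\eps\|_{C_TH^{-\kk}}&\le\eps^{-\kk}.\label{tail}
\end{align}
\end{proposition}

\begin{proof}
Let $R=\eps^{-\kk/C_*}$. We take $C_*=C_*(r)$ so large that every factor $O(R^C)$
below is at most $\eps^{-\kk/4}$ for small $\eps$.

By invariance and Lemma \ref{LEM:sup}, the $L^q(\PP)$ norm of
$\|\Pi_Mu_\eps\|_{C_TL^2}$ is $\les(M/\eps)^{C/q}(q+\log M)^C$. Summing against
$M^{-\kk}$ over dyadic $M$, we see that \eqref{tail} holds with overwhelming
probability. Let $\EE_\eps^\kk$ be the event on which \eqref{tail} holds and, for
all dyadic $K\in[K_0,K_1]$, the functions $v$ and $e$ of Lemma \ref{LEM:low} satisfy
\begin{equation}\label{good}
\|v\|_{C_TL^\infty}\le R,\qquad\|e\|_{C_TL^2}\le RK^{-1/7}.
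\end{equation}
It has overwhelming probability by (M2). By Proposition \ref{PROP:U}, we may choose
$\eps_\kk$ so that, for $\eps\le\eps_\kk$ and these $K$, the pair $(v_0,e_0)$ also
satisfies \eqref{good}, and $\sigma_K+\|U(t,t')\|\le R$.

\smallskip\noindent
$\bullet$ \textbf{Upper bound.}
Let $\Theta(t)=\int_0^t\vartheta_K(v)\,dt'$ and $\wt v=e^{i\Theta}v$. By
\eqref{low}, the function $\zeta=e^{i\Theta}(v-e)$ solves
\[
i\dt\zeta=A\zeta+G_K(\wt v)
+e^{i\Theta}\big(\vartheta_K(v)e-\eps^2\omega_+^2v\big),
\qquad\zeta(0)=\Pi_K\phi .
\]
Define $\zeta_0$ in the same way from $v_0$, and put $w=\zeta-\zeta_0$. Then
$\wt v-\wt v_0=w+e^{i\Theta}e-e^{i\Theta_0}e_0$. Since $|\wt v-\wt v_0|\le2R$, we
have the pointwise bound
\[
|\wt v-\wt v_0|^2\les|w|^2+R(|e|+|e_0|).
\]
By \eqref{taylor}, \eqref{range}, and \eqref{good}, it follows that $w(0)=0$ and
\[
i\dt w=Aw+\LL(\wt v_0)w+f,\qquad
\|f\|_{L^2}\les R^C\big(\eps^2K^4+\|w\|_{L^4}^2\big).
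\]
Let $X(t)=\|w\|_{L^\infty([0,t];L^2)}+\|w\|_{L^4([0,t]\times\T^2)}$. We estimate the
first norm by Duhamel's formula for $U$. We then estimate the second by Duhamel's
formula for $S$ and by \eqref{L4}, with $\theta$ so small that $K^\theta\le R$. The
result is
\[
X(t)\le\eps^{-\kk/4}\big(\eps^2K^4+X(t)^2\big).
\]
Since $X(0)=0$ and $\eps^2K^4\le\eps^{4\kk}$, continuity gives
$X(T)\le2\eps^{2-\kk/4}K^4$. Finally, $\vartheta_K$ is invariant under phase
rotations, so \eqref{taylor} yields
$|\Theta-\Theta_0|\les R^C\|\wt v-\wt v_0\|_{C_TL^2}$. Undoing the gauge transform,
we obtain \eqref{up}.

\smallskip\noindent
$\bullet$ \textbf{Lower bound.}
Let $K=K_1$ and $t=\eps^\kk$. Subtracting the two identities \eqref{low}, we get
\begin{align*}
(v-v_0)(t)={}&i\eps^2t\,\omega_+^2S(t)\Pi_K\phi
+i\eps^2\int_0^tS(t-t')\omega_+^2\big(v(t')-S(t')\Pi_K\phi\big)dt'\\
&-i\int_0^tS(t-t')\big(F_K(v)-F_K(v_0)\big)dt'+(e-e_0)(t).
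\end{align*}
We have $\omega_+\ge A/2$ on $\Pi_KL^2$. By the law of large numbers, almost surely
$\|A^2\Pi_K\phi\|_{L^2}\gtrsim K^4$ for large $K$. After decreasing $\eps_\kk$, the
first term thus has $L^2$ norm $\gtrsim\eps^2tK^4\sim\eps^{5\kk}$.

By \eqref{low} and \eqref{good}, the second term is
$O(\eps^2tK^4(tR^C+RK^{-1/7}))=o(\eps^{5\kk})$. By \eqref{taylor}, the third is at
most $\|v-v_0\|_{C_TL^2}$. The last is $O(RK^{-1/7})=o(\eps^{5\kk})$. This proves
\eqref{down}.
\end{proof}

\subsection{Propagation in the parameter}

\begin{proposition}\label{PROP:prop}
There are events $\EE_\eps$ of overwhelming probability with the following
property. For every $\theta,\dl\in(0,1)$, there is an almost surely positive random
variable $\eps_{\theta,\dl}$ such that, if $\eps\le\eps_{\theta,\dl}$ and $\EE_\eps$
occurs, then for all $\wt\eps$ with $|\wt\eps-\eps|\le\exp(-\eps^{-\theta})$ the
solution $u_{\wt\eps}$ exists on $[0,T]$ and
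\[
\|u_{\wt\eps}-u_\eps\|_{C_TH^{-\dl}}\le\eps .
\]
\end{proposition}

It is essential that $\EE_\eps$ does not depend on $\theta$.

\begin{proof}
Let $N=\eps^{-6/\beta}$, and let $M\sim\eps^{-1/20}$ be dyadic. Set
\[
V_1=(r+1)W^{r,r}(u_\eps),\qquad V_2=rW^{r+1,r-1}(u_\eps).
\]
Define $V_j'$ in the same way with $W_N$ in place of $W$, and let
$V_j''=V_j-V_j'$. Let $\EE_\eps$ be the part of $\EE_\eps^{1/300}$ on which
$u_\eps$ is global, \eqref{ident} holds, and
\begin{gather}
\|\NN(u_\eps)\|_{L^1_T\CC^{-\beta}}+\|V_j\|_{L^1_T\CC^{-\beta}}\le\eps^{-1},
\qquad\|V_j''\|_{L^1_T\CC^{-\beta}}\le\eps^2,\label{E1}\\
\|(\Pi_N-\Pi_M)u_\eps\|_{L^{40r}([0,T]\times\T^2)}\le\log(1/\eps).\label{E2}
\end{gather}
By invariance, \eqref{w1}, and (M2), \eqref{E1} holds with overwhelming
probability. So does \eqref{E2}, by \eqref{w4} with $m=40r$ and $q=M^{1/(10r)}$,
followed by the inequalities of Minkowski and Markov.

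Assume that $\EE_\eps$ occurs and that $\eps$ is small. We control the remaining
frequencies by comparison with $u_0$. By Bernstein's inequality and \eqref{up} with
$K=K_0$,
\[
\|\Pi_M(u_\eps-u_0)\|_{C_TL^\infty}\les M\eps^{\frac2{29}-\frac1{300}}\le1 .
\]
Together with Proposition \ref{PROP:U} and \eqref{E2}, this bounds $\Pi_Nu_\eps$ in
$L^{40r}([0,T]\times\T^2)$ by $\log^C(1/\eps)$. Since
$|V_j'|\les|\Pi_Nu_\eps|^{2r}+\sigma_N^r$, we obtain
\[
\|V_j'\|_{L^{20}([0,T]\times\T^2)}\le\log^C(1/\eps).
\]
Hence Lemma \ref{LEM:pot} applies with $\theta/200$ in place of $\theta$. Moreover,
$\|z_\eps\|_{C_TH^s}\les\eps^{-2}$ by \eqref{duh2} and \eqref{E1}.

Let $w=z_{\wt\eps}-z_\eps$, and consider an interval $[0,t_0]\subset[0,T]$ on which
$z_{\wt\eps}$ exists and $\|w\|_{H^s}\le1$. By \eqref{zeq} and \eqref{ident},
\[
w=g-\II_\eps(V_1w+V_2\bar w).
\]
Here $g$ collects the effect of replacing $\II_\eps$ by $\II_{\wt\eps}$ and
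$\Xi_\eps$ by $\Xi_{\wt\eps}$, together with the terms of degree at least two in
$w$. By \eqref{prod}, \eqref{duh2}, and Lemma \ref{LEM:Xi}, there is $\alpha>0$ such
that, for small $\eps$,
\[
\|g\|_{CH^s}\le\eps^{-C}\big(|\wt\eps-\eps|^\alpha+\|w\|_{CH^s}^2\big).
\]
Lemma \ref{LEM:pot} now gives
\[
\|w\|_{CH^s}\le\exp(\eps^{-\theta/2})
\big(\exp(-\alpha\eps^{-\theta})+\|w\|_{CH^s}^2\big).
\]
By continuity, $\|w\|_{CH^s}\le\exp(-\frac\alpha2\eps^{-\theta})$ for as long as
$z_{\wt\eps}$ exists in $[0,T]$. By Lemma \ref{LEM:lwp}, it exists on the whole
interval. The difference $\Psi_{\wt\eps}-\Psi_\eps$ is controlled in $C_TH^{-\dl}$
by Lemma \ref{LEM:Xi}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(ii)} and \textup{(iii)}]
Fix $0<\dl\le\frac18$ and $0<\kk<\min(\dl,\frac1{300})$.

\smallskip\noindent
$\bullet$ \textbf{Step 1.}
Suppose that $\eps$ is small and that $\EE_\eps^\kk$ occurs. We use \eqref{up} for
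the frequencies up to $K_0$ and for each dyadic block between $K_0$ and $K_1$.
Above $K_1$, we use \eqref{tail} and the fact that $u_0\in C_TH^{-\kk}$. This gives
\[
\|u_\eps-u_0\|_{C_TH^{-\dl}}
\les\eps^{\frac2{29}-\kk}+\eps^{2-\kk}K_1^{4-\dl}+\eps^{-\kk}K_1^{\kk-\dl}
\les\eps^{\frac\dl2-2\kk},
\]
because $\frac\dl2\le\frac1{16}<\frac2{29}$. In the other direction, \eqref{down}
gives
\[
\|u_\eps-u_0\|_{C_TH^{-\dl}}\ge K_1^{-\dl}\eps^{6\kk}\ge\eps^{\frac\dl2+6\kk}.
\]

\smallskip\noindent
$\bullet$ \textbf{Step 2.}
There is $a\in(0,1)$ such that $\EE_\eps^\kk\cap\EE_\eps$ fails with probability at
most $\exp(-\eps^{-a})$ for small $\eps$. Let $\theta=a/2$. In each interval
$[2^{-k-1},2^{-k}]$, choose a deterministic net $\mathcal D_k$ with mesh at most
$\exp(-2^{(k+1)\theta})$ and with $O(\exp(2^{(k+1)\theta}))$ points. We have
\[
\sum_k\exp\big(2^{(k+1)\theta}-2^{ka}\big)<\infty .
\]
By the Borel--Cantelli lemma, almost surely $\EE_\eps^\kk\cap\EE_\eps$ occurs for
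every $\eps\in\mathcal D_k$, once $k$ is large enough.

\smallskip\noindent
$\bullet$ \textbf{Step 3.}
Every small $\wt\eps$ lies within $\exp(-\eps^{-\theta})$ of such a point $\eps$. By
Proposition \ref{PROP:prop} and Step 1, almost surely, for all sufficiently small
$\wt\eps$, the solution $u_{\wt\eps}$ exists on $[0,T]$ and
\[
\wt\eps^{\,\frac\dl2+7\kk}\le\|u_{\wt\eps}-u_0\|_{C_TH^{-\dl}}
\le\wt\eps^{\,\frac\dl2-3\kk}.
\]
We intersect these events over integer $T$ and rational $\dl,\kk$, and we include
negative times by reflection. Since the norms are monotone in $T$ and $\dl$, this
proves (iii). It also proves the existence statement in (ii) and the continuity at
$\eps=0$. Continuity at positive $\eps$ follows from Lemmas \ref{LEM:lwp} and
\ref{LEM:Xi}.
\end{proof}

\appendix
\section{Random tensors}

We need the random tensor estimate of Deng, Nahmod, and Yue \cite{DNY2} with a
logarithmic loss in place of a small power of $K$. This version is known. The
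proof below, by decoupling and the noncommutative Khintchine inequality, follows
the approach of \cite{HP,BLNH,Kan}.

\begin{lemma}\label{LEM:RT}
Let $k\ge1$, and let $\mathfrak h_{nn_0\dots n_k}$ be a deterministic tensor
supported on frequencies of size at most $K$. Let
\[
\mathsf M_{nn_0}=\sum_{n_1,\dots,n_k}\mathfrak h_{nn_0\dots n_k}
\wick{g_{n_1}^{\iota_1}\cdots g_{n_k}^{\iota_k}}.
\]
Then, for $q\ge\log K$,
\[
\big\|\|\mathsf M\|_{\ell^2\to\ell^2}\big\|_{L^q(\mu)}
\les_kq^{k/2}\max_{B\subset\{1,\dots,k\}}\|\mathfrak h\|_B .
\]
\end{lemma}

\begin{proof}
Let $X$ be a polynomial in a Gaussian vector $g$, with values in a normed space,
and let $g'$ be an independent copy of $g$. Pisier's inequality \cite{Pis} states
that
\[
\|X(g)-\E X(g)\|_{L^q}\le\tfrac\pi2\|DX(g)[g']\|_{L^q}.
\]
Wick polynomials of positive degree are centered, and Wick ordering commutes with
differentiation. Applying the inequality $k$ times, we may therefore replace the
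Wick product by $\prod_j(g_{n_j}^{(j)})^{\iota_j}$, where the $g^{(j)}$ are
independent copies of $g$.

Let $\mathfrak S_q$ be the Schatten class. For matrices $\mathsf B_m$ and $q\ge2$,
the noncommutative Khintchine inequality \cite{LP,HP} reads
\[
\Big\|\sum_mg_m\mathsf B_m\Big\|_{L^q(\mu;\mathfrak S_q)}
\les\sqrt q\,\max\Big(
\Big\|\Big(\sum_m\mathsf B_m\mathsf B_m^*\Big)^{1/2}\Big\|_{\mathfrak S_q},
\Big\|\Big(\sum_m\mathsf B_m^*\mathsf B_m\Big)^{1/2}\Big\|_{\mathfrak S_q}\Big).
\]
The two quantities on the right are the norms of the block row and the block column
formed by the $\mathsf B_m$. Applying the inequality to $g^{(j)}$ thus moves $n_j$
to the input or to the output. After $k$ applications, we reach the matrices that
define $\|\mathfrak h\|_B$. Their dimensions are at most $(3K)^{2k+2}$. For
$q\ge\log K$, their $\mathfrak S_q$ norms are thus comparable to their operator
norms.
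\end{proof}

\end{document}
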